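\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\Hn}{\mathcal H^{n-1}}
\newcommand{\cp}{\mathfrak c}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}

\title[Sharp stability of the positive mass theorem]
{Stability of the positive mass theorem with the sharp area bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
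We show that, in every dimension $n\geq3$, the sets removed in the stability theorems of Dong--Song and Wang--Zhang can be chosen with boundary area at most that of the Schwarzschild horizon of the same mass. This bound is optimal. For $n=3$ it is the bound $16\pi m^2$ conjectured by Ilmanen. The proof uses a conformal flow with a Robin boundary condition to show that the deficit in the Penrose inequality pays for every cut needed for measured Gromov--Hausdorff convergence.
\end{abstract}
\maketitle

\section{Introduction and main results}

By the positive mass theorem, a complete asymptotically flat manifold of nonnegative scalar curvature has ADM mass $m\geq0$, and is Euclidean if $m=0$ \cite{SY,Witten,BW,KWW}. The Riemannian Penrose inequality refines this by bounding the area of an outermost minimal hypersurface by
\[
 \A(m):=\omega_{n-1}(2m)^{\frac{n-1}{n-2}},\qquad \omega_{n-1}:=\Hn(S^{n-1}).
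\]
It is due to Huisken--Ilmanen and Bray for $n=3$, to Bray--Lee for $n\leq7$, and to Bi--Zhu in general \cite{HI,Bray,BL,BZ}.

Huisken and Ilmanen conjectured that a manifold of small mass becomes Gromov--Hausdorff close to Euclidean space once a set of small boundary area is removed \cite[Section~9]{HI}. Dong and Song proved this for $n=3$, with area at most $m^2/\xi(m)$ for any prescribed function $\xi$ tending to zero \cite{DS}. Wang and Zhang proved it for all $n$ \cite{WZ}. Their coordinate regions have metric distortion $C\sqrt\eps$ and boundary area $C(m/\eps)^{(n-1)/(n-2)}$, where $\eps\to0$. In both works the ratio of the area bound to $\A(m)$ diverges. Ilmanen conjectured that area $\A(m)=16\pi m^2$ suffices when $n=3$. This is recorded, and left open, in \cite[Conjecture~1.2]{DS}. We prove it, together with its analogue in every dimension.

Asymptotic flatness and mass are understood as in \cite[Section~2]{WZ}. An \emph{exterior region} is a closed connected $n$-dimensional submanifold with smooth compact boundary, possibly empty, that contains a neighborhood of infinity in the distinguished end. Its length metric is denoted by $\widehat d_g$.

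\begin{theorem}\label{thm:main}
Let $n\geq3$, and let $(M_i^n,g_i)$ be complete, connected, oriented manifolds without boundary, with finitely many ends, all asymptotically flat, and with $0\leq R_{g_i}\in L^1(M_i)$. Suppose that the mass $m_i$ of a distinguished end tends to zero. Then there are exterior regions $\widehat E_i\subset M_i$ with
\[
 \Hn_{g_i}(\partial\widehat E_i)\leq\omega_{n-1}(2m_i)^{\frac{n-1}{n-2}}
\]
such that, for all base points $x_i\in\widehat E_i$,
\[
 (\widehat E_i,\widehat d_{g_i},x_i,dV_{g_i})
 \xrightarrow{\mathrm{pmGH}}(\R^n,d_{\mathrm{Eucl}},0,dx).
\]
\end{theorem}

We deduce this from a scale-invariant statement about a single manifold. A map $\Phi$ has \emph{distortion} at most $\Lambda$ if $\Lambda^{-1}|v|\leq|d\Phi(v)|\leq\Lambda|v|$ for all $v$.

\begin{theorem}\label{thm:quant}
For $n\geq3$ and $\eps>0$ there is $C=C(n,\eps)$ with the following property. Let $(M^n,g)$ be as in Theorem~\ref{thm:main}, with mass $m>0$, and put $\rho:=m^{1/(n-2)}$. There are an exterior region $\widehat E$ with $\Hn(\partial\widehat E)\leq\A(m)$ and a Borel map $F:\widehat E\to\R^n$ such that
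\begin{equation}\label{eq:dist}
 \bigl|\widehat d_g(x,y)-|F(x)-F(y)|\bigr|\leq\eps|F(x)-F(y)|+C\rho
\end{equation}
for all $x,y\in\widehat E$. Moreover, $F$ embeds a relatively open set $G\subset\widehat E$ with distortion at most $1+\eps$, and
\begin{equation}\label{eq:vol}
 \operatorname{Vol}_g(\widehat E\setminus G)+|\R^n\setminus F(G)|\leq C\rho^n.
\end{equation}
\end{theorem}

The Schwarzschild manifolds show that the area bound cannot be lowered; see Remark~\ref{rem:sharp}.

Here is the idea of the proof. Three things obstruct convergence: deep or voluminous wells, small shortcuts, and wormholes between distant places. We remove the wells by minimizing area plus penalties for depth and volume. The minimizer is not a minimal hypersurface, but we show that it still satisfies the Penrose inequality. We also show that its deficit is at least a multiple of a number $\kappa$, the least Dirichlet energy of a coordinate defect outside boundedly many balls. The shortcuts and wormholes can be treated at a cost that is an arbitrarily small multiple of $\kappa$, so the deficit pays for them.

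The flow is modeled on Bray's conformal flow, and we use his doubling argument \cite{Bray}. Applying a stability theorem to the conformally closed double is an idea of Dong \cite{Dong}. Our coordinates come from the energy estimate of Wang and Zhang, and our choice of level sets follows Dong and Song. Other mass inequalities for nonminimal boundaries appear in \cite{MM,HM}.

\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:prelim} collects the quoted results and the basic facts about minimizers and charts. Section~\ref{sec:push} proves a Penrose inequality with a mean curvature error. Section~\ref{sec:cap} proves a mass--capacity inequality with a remainder. Section~\ref{sec:flow} contains the flow and the main estimate, Proposition~\ref{prop:main}. Section~\ref{sec:sep} treats shortcuts and wormholes, and Section~\ref{sec:final} proves the two theorems.

\section{Preliminaries}\label{sec:prelim}

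\subsection{Exteriors and conformal factors}
Set
\[
 q:=\frac{n-1}{n-2},\qquad p:=2q,\qquad p':=\frac p{p-1}=2-\frac2n,\qquad
 c_n:=\frac1{(n-2)\omega_{n-1}}.
\]
All constants may depend on $n$. The letter $\eta$ denotes a positive number that can be taken arbitrarily small. We write $|\cdot|$ for volume or area.

An \emph{exterior} $X$ is a complete, connected, oriented manifold with one asymptotically flat end and smooth compact boundary. The unit normal $\nu$ points into $X$, and $H:=\operatorname{div}\nu$. Cutting off the other ends of $M$ at large spheres gives an exterior with $H<0$, called a \emph{truncation}. A \emph{region} is a set $E\subset X$ of finite perimeter with bounded complement. The perimeter $P(E)$ includes the part of the boundary on $\partial X$. The perimeter of $S$ in an open set $O\subset\operatorname{int}X$ is $P(S;O)$.

A smooth function $U\geq1$ is \emph{admissible} if $U\to1$ at infinity, $\partial_\nu U\leq0$, and $\Delta U\leq0$ with equality outside a compact set. Put
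\[
 J(U):=-c_n\Bigl(\int_X\Delta U+\int_{\partial X}\partial_\nu U\Bigr),\qquad g_U:=U^{\frac4{n-2}}g.
\]
Then $\int_{\{U=t\}}|dU|\leq J(U)/c_n$ for almost every $t$, and
\begin{equation}\label{eq:conf}
\begin{gathered}
 m(g_U)=m(g)+2J(U),\qquad dA_{g_U}=U^p\,dA_g,\\
 H_{g_U}=U^{-\frac n{n-2}}(HU+p\,\partial_\nu U),\qquad
 R_{g_U}=U^{-\frac{n+2}{n-2}}(RU-2p\Delta U).
\end{gathered}
\end{equation}

An open region $O$ is \emph{$(\Lambda,b)$-isoperimetric} if
\[
 |S|^{\frac{n-1}n}\leq\Lambda\bigl(P(S;O)+b\bigr)\qquad\text{for all bounded }S\subset O.
\]
We call $X$ \emph{$\Lambda$-bounded} if $|m|\leq\Lambda$, $|\partial X|\leq\Lambda$, and $X$ contains a $(\Lambda,\Lambda)$-isoperimetric region of perimeter at most $\Lambda$.

\begin{lemma}\label{lem:level}
Let $U$ be admissible and $J:=J(U)$. Let $O$ be $(\Lambda,b)$-isoperimetric for a metric that is $\Lambda$-comparable to $g$ on $\{U<2\}$. Then for some $t\in(\frac32,2)$,
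\[
 |O\cap\{U=t\}|\leq C(\Lambda)(b+J^q).
\]
In particular, $O\cap\{U<t\}$ is $(C(\Lambda),b+J^q)$-isoperimetric for $g$ and for $g_U$.
\end{lemma}

\begin{proof}
Let $V(t):=|O\cap\{U>t\}|$ and $A(t):=|O\cap\{U=t\}|$. For almost every $t\in(1,2)$ we have $A^2\leq-CJV'$ and $V^{(n-1)/n}\leq\Lambda(A+b)$. If $V(\frac32)^{(n-1)/n}>2\Lambda b$, then $(V^{-(n-2)/n})'\geq c/J$ on $(1,\frac32)$. In either case $V(\frac32)^{(n-1)/n}\leq C(b+J^q)$. Hence $\int_{3/2}^2A\leq C(JV(\frac32))^{1/2}\leq C(b+J^q)$.
\end{proof}

\subsection{Quoted results}
Besides the positive mass theorem, we use the following three results.

\begin{theorem}[{\cite[Section~7 and Lemma~9.2]{WZ}}]\label{thm:WZ}
Let $(M,g)$ be as in Theorem~\ref{thm:main}. After an arbitrarily small change of the metric, in the bi-Lipschitz sense, and of the mass $m$, there are smooth maps $\Phi:M\to\R^n$ and $Q:M\to[0,\infty)$ such that
\[
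 \sum_{a,b}\bigl(\langle d\Phi^a,d\Phi^b\rangle-\delta^{ab}\bigr)^2\leq Q,\qquad
 \int_{\{Q<6\eps\}}|dQ|^2\leq C\eps m\quad(0<\eps<\eps_0(n)).
\]
On the distinguished end, $\Phi=x+o(|x|)$, $d\Phi\to\operatorname{Id}$ and $Q\to0$. On the other ends, $Q\to2n$.
\end{theorem}

\begin{theorem}[{\cite[Theorem~1.2]{BZ}}]\label{thm:BZ}
Let $E$ be a connected region with closure in the interior of an exterior with $R\geq0$ and mass $m$. Suppose that $\partial E$ is almost minimizing, that its regular part is minimal, and that every proper subregion has larger perimeter. Then $P(E)\leq\A(m)$. Equality holds only if $\overline E$ is isometric to a Schwarzschild exterior.
\end{theorem}

The third is Miao's smoothing \cite[Proposition~3.1 and Section~4.1]{Miao}. Glue two manifolds along isometric compact boundaries with mean curvatures $H_1,H_2$. The resulting metric is a uniform limit of smooth metrics that agree with it outside a collar $\{|t|<\delta\}$ and satisfy
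\begin{equation}\label{eq:miao}
 R\geq-C-2(H_1+H_2)^+\varrho_\delta(t)
\end{equation}
in the collar. Here $\varrho_\delta\geq0$ has integral one, and $C$ is independent of $\delta$. If $R\geq0$ on both pieces and $H_1+H_2\leq0$, conformal factors tending uniformly to one restore $R\geq0$, and the masses converge.

\subsection{Minimizing regions}
Let $a$ be smooth, bounded, integrable, and nonpositive outside a compact set. An \emph{$a$-minimizer} is a region minimizing $P(E)+\int_Ea$. Large coordinate spheres are barriers, so minimizers exist. By submodularity of perimeter there is a smallest one. We always take open representatives.

We use the standard regularity theory; see \cite{Maggi} and \cite[Theorem~1.3]{HI}. The set $E$ has positive lower density at each point of $\partial E$. Its boundary is $C^{1,1}$ near $\partial X$. Elsewhere it is smooth outside a compact singular set of zero area, which no ball contained in $E$ touches. We have $H=a$ off $\partial X$, and $H=H_{\partial X}$ almost everywhere on the contact set $\partial E\cap\partial X$. There is no contact where $H_{\partial X}<a$.

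If $a\geq0$, then $E$ is connected. Comparing $E$ with $E\setminus\{\psi>t\}$ gives
\begin{equation}\label{eq:calib}
 \int_{\partial E}\psi+\int_Ea\psi\leq|D\psi|(E)
\end{equation}
for $0\leq\psi\in BV$ vanishing at infinity. We call $X$ \emph{$\eta$-minimizing} if $|\partial X|\leq P(E)+\eta$ for all regions $E$. The same comparison then gives, for every region $E$ and every Lipschitz $\psi$ with $0\leq\psi\leq1$,
\begin{equation}\label{eq:almost}
 \int_{\partial X}\psi\leq\int_{\partial E}\psi+\int_{X\setminus E}|d\psi|+\eta.
\end{equation}

Part (a) of the next lemma is a version of Gromov's mean convex smoothing \cite{Gromov}, which is also used in \cite{BZ}.

\begin{lemma}\label{lem:smooth}
Let $E$ be a connected region with the regularity just described. Let $k,k'$ be continuous functions, with $H\leq k$ almost everywhere on $\partial E$.
\begin{enumerate}
\item[(a)] There are exteriors $X_j\subset E$ exhausting $E$, with $H\leq k+o(1)$, whose boundary area measures converge to that of $E$. Moreover $\int_{\partial X_j}(H-k')^+\to\int_{\partial E}(H-k')^+$.
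\item[(b)] Suppose that $E$ is an $a$-minimizer and $a,k,k'\geq0$. There is an exterior $X'\subset E$ with $H\leq k+\eta$, for which $P+\int a$ and $\int(H-k')^+$ exceed their values for $E$ by at most $\eta$, and
\begin{equation}\label{eq:trace}
 \int_{\partial X'\cap\{H\geq0\}}\psi\leq C(n)\int_{X'}|d\psi|\qquad(0\leq\psi\in C_c^1(X')).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The mean curvature of a graph is affine in the second derivatives. Hence mollification approximates a $C^{1,1}$ hypersurface in $C^1\cap W^{2,1}$ and preserves $H\leq k$ up to $o(1)$. After mollifying near $\partial X$ and moving slightly into $E$, we may assume that the regular part $\mathcal R$ of $\partial E$ is smooth.

Let $u:=\dist(\cdot,\partial E)$ on $E$. Nearest points lie in $\mathcal R$. By the Riccati equation, the parallel hypersurfaces along minimizing segments have $H\leq k+o(1)$ as $u\to0$. In particular, $|\{u=s\}|\leq P(E)+o(1)$ as $s\to0$.

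Almost every small $s$ is a regular value of $u$; compare \cite{Rifford}. Indeed, at a critical point $x$ there are nearest points $z_i$ and weights $t_i>0$ with $\sum t_i=1$ and $\sum t_i\exp_x^{-1}z_i=0$. Then $(x,z_i,t_i)$ is a critical point of the smooth function $\sum t_i\dist(x,z_i)^2$, with value $u(x)^2$, and Sard's theorem applies.

For regular $s$, semiconcavity of $u$ shows that $\{u\geq s\}$ is a Lipschitz domain of positive reach \cite{Bangert}. For small $t$, its $t$-neighborhood $Z$ has $C^{1,1}$ boundary, with principal curvatures at most $C_s$. The area of $\partial Z$ tends to $|\{u=s\}|$ as $t\to0$. Let $x\in\partial Z$ be a point of twice differentiability, and let $y$ be its projection to $\{u\geq s\}$.

If $y$ has a unique nearest point in $\partial E$, then $x$ lies on the segment joining them. The set $\{u\geq s-t\}$ contains $Z$ and has smooth boundary at $x$, so $H(x)\leq k+o(1)$. Otherwise the normal cone at $y$ has dimension at least two. Then $\partial Z$ contains an arc of $\partial B_t(y)$ starting at $x$, and $H(x)\leq nC_s-1/(2t)$.

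Take $t\ll s$, mollify, and keep the unbounded component. The resulting boundaries converge in $C^1\cap W^{2,1}$ near compact subsets of $\mathcal R$. The rest has small area, by the total area bound. This proves (a).

(b) Fix a positive, smooth, rapidly decaying function $\zeta$. Let $E'$ be a $(-\eta'\zeta)$-minimizer in $X_j$, with $j$ large and then $\eta'$ small. We have $P(E')\leq|\partial X_j|$, and $H<0$ off the contact set. The Sobolev inequality of $X_j$ absorbs the volume term in \eqref{eq:calib}. Thus $E'$ is connected and $\int_{\partial E'}\psi\leq2|D\psi|(E')$.

Apply (a) to $E'$, with an upper bound for $H$ that is negative outside a small compact neighborhood $T$ of the contact set. The resulting exteriors $X'_l$ have all the required properties except possibly \eqref{eq:trace}. Suppose that $\int_{X_l'}|d\psi_l|=1$. A subsequence converges in $L^1_{\rm loc}(E')$ to some $\psi$ with $|D\psi|(E')\leq1$. Let $T_t$ be the layer between heights $t$ and $2t$ over $T$, along a transverse vector field that is nearly normal. The boundaries converge in $C^1$ near $T$. Integration along the field gives, for small $t$,
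\[
 \limsup_l\int_{\{H\geq0\}}\psi_l\leq C+\frac Ct\int_{T_t}\psi\leq C+C\int_{\partial E'}\psi\leq C(n).
\]
Hence \eqref{eq:trace} holds for large $l$.
\end{proof}

\subsection{Charts}
A \emph{chart} on $X$ is a pair $(\Phi,\chi)$. Here $\chi:X\to[0,1]$ is Lipschitz and vanishes near infinity, and $\Phi:\{\chi<1\}\to\R^n$ is a smooth embedding of bounded distortion taking neighborhoods of infinity to neighborhoods of infinity. Its \emph{energy} is $\int|d\chi|^2$. It has \emph{size} $r$ if
\[
 \int|d\chi|^2\leq r^{n-2},\qquad|\{0<\chi<1\}|\leq r^n.
\]
The chart is \emph{interior} if $\chi=1$ on $\partial X$. In that case we also regard $\chi$ as a compactly supported Lipschitz function on $\R^n$, equal to one off the image of $\Phi$. The following facts hold with constants depending on the distortion.
\begin{enumerate}
\item[(C1)] For an interior chart, replacing $\chi$ by $(2\chi-1)^+$ gives a size $r$ with $r^{n-2}\leq C\int|d\chi|^2$. This is the Euclidean Sobolev inequality.
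\item[(C2)] An interior chart for $g_U$ can be restricted to $\{U<1+\eps\}$, by taking the maximum of $\chi$ and a function of $U$. This adds at most $C(\eps)J(U)$ to the energy and gives a chart for $g$.
\item[(C3)] Some $t\in(\frac14,\frac12)$ has $|\{\chi=t\}|\leq4r^{n-1}$. If the chart is interior, $\{\chi<t\}$ is $(C,r^{n-1})$-isoperimetric. If $X$ is $\eta$-minimizing, it is $(C,r^{n-1}+\eta)$-isoperimetric for any chart.
\end{enumerate}

\begin{lemma}\label{lem:chart}
An exterior with $R\geq0$ and $H<0$ has mass $m\geq0$. For all $\eps,\eta>0$ it has an interior chart of distortion at most $1+\eps$ and energy at most $C(\eps)m+\eta$.
\end{lemma}

\begin{proof}
Double $X$ if $\partial X\neq\varnothing$, smooth the double, and apply Theorem~\ref{thm:WZ}. For small $\eps$, the function $w:=\min\{1,(2-Q/\eps^2)^+\}$ has energy at most $C(\eps)m+\eta$. On its support, $\Phi$ is a proper local diffeomorphism of distortion $1+C\eps$, injective near infinity. Put
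\[
 w'(x):=\bigl(w(x)-\max\{w(x'):x'\neq x,\ \Phi(x')=\Phi(x)\}\bigr)^+,
\]
where $\max\varnothing=0$. Locally only finitely many sheets occur, so $w'$ is Lipschitz. The map $\Phi$ is injective on $\{w'>0\}$. Almost everywhere, $dw'$ involves at most two points of a fiber, so the area formula gives $\int|dw'|^2\leq C\int|dw|^2$.

Let $\tau$ be the reflection of the double. The set $\{w'>w'\circ\tau\}$ is disjoint from its reflection, so it projects injectively into $\operatorname{int}X$. Transport $\Phi$ and $\chi:=1-(w'-w'\circ\tau)^+$ by this projection, and rename $\eps$.
\end{proof}

\section{Detaching a minimizer from the boundary}\label{sec:push}

In this section, we find a conformal factor that lowers the mean curvature of $\partial X$ wherever the new minimizer touches it. The factor is obtained from a fixed point argument, and its flux is controlled by the area it creates.

\begin{proposition}\label{prop:push}
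Let $X$ be an exterior, $a$ as in Section~\ref{sec:prelim}, $h>0$ a continuous function on $\partial X$, and $J_*>0$. Put
\[
 B(U):=\min_E\Bigl(P_{g_U}(E)+\int_Ea\,dV_g\Bigr).
\]
There is a harmonic admissible $U$ with $J(U)\leq J_*$ such that
\begin{equation}\label{eq:push}
 J(U)\leq C(n)\int_{\partial X}(h+\sigma^{1-p'}h^{p'})+\sigma\bigl(B(U)-B(1)\bigr)
\end{equation}
for all $\sigma\in(0,1]$. If $J(U)<J_*$, then $-p\,\partial_\nu U\geq hU$ on the contact set of the smallest minimizer for $B(U)$.
\end{proposition}

\begin{proof}
For small $\tau$, take a maximal $(\tau/2)$-separated set $\{x_i\}\subset\partial X$. Let $0\leq\zeta_i\leq1$ be smooth, equal to one on $B_{\tau/2}(x_i)$, and supported in $B_\tau(x_i)$. For a vector $s=(s_i)\geq0$, let $U_s$ be the harmonic admissible function with $-\partial_\nu U_s=\sum s_i\zeta_i$. Put $\theta_i(E):=\tau^{-n}|E\cap B_\tau(x_i)|$. For a large dimensional constant $K$, let $T(s)$ be the convex hull of the vectors
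\[
 \bigl(Kh(x_i)U_s(x_i)\theta_i(E)\bigr)_i,\qquad E\text{ a minimizer for }B(U_s).
\]
By compactness of minimizers, $T$ is bounded and has closed graph on the simplex $\{J(U_s)\leq J_*\}$. Apply Kakutani's theorem to the composition of $T$ with the radial retraction onto this simplex. We obtain $s$ in the simplex with $s\in tT(s)$, where $0<t\leq1$, and $t=1$ unless $J(U_s)=J_*$. Set $U:=U_s$.

The function $f:=-\partial_\nu U$ satisfies $f\leq C\sup h\sup U$ and $\int f\leq J_*/c_n$. The Neumann kernel is $O(\dist^{2-n})$, which is integrable on $\partial X$. Splitting it near the diagonal gives $\sup U\leq\frac12\sup U+C(X,h,J_*)$. Hence $f$ is bounded, and $U$ is bounded in $C^{1/2}$, independently of $\tau$. For small $\tau$, both $U$ and $h$ therefore vary by a factor of at most two on each $B_{2\tau}(x_i)$.

Write $h_i:=h(x_i)$ and $U_i:=U(x_i)$. For some minimizer $E$,
\[
 J(U)\leq C\sum_ih_iU_i\theta_i(E)\tau^{n-1}.
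\]
The terms with $U_i\leq4$ contribute at most $C\int h$. For the others use $h_iU_i\leq C\sigma^{1-p'}h_i^{p'}+c\sigma U_i^p$, with $c$ small. Since $E\subset X$, the Poincar\'e inequality gives $\theta_i(E)\tau^{n-1}\leq C|\partial E\cap B_{2\tau}(x_i)|$. Thus
\[
 \sum_{U_i>4}U_i^p\theta_i(E)\tau^{n-1}\leq C\int_{\partial E}(U^p-1)\leq C\bigl(B(U)-B(1)\bigr),
\]
which proves \eqref{eq:push}.

Suppose that $t=1$ and that the smallest minimizer touches $\partial X$ at a point $x$ within $\tau/2$ of $x_i$. Its lower density estimate at scale $\tau$ has a dimensional constant. Every minimizer contains the smallest one, so every minimizer has $\theta_i\geq c(n)$. Hence $f(x)\geq s_i\geq cKh_iU_i\geq h(x)U(x)$.
\end{proof}

\begin{corollary}\label{cor:push}
Let $X$ have $R\geq0$ and mass $m$, and contain a $(\Lambda,b)$-isoperimetric region of perimeter at most $b>0$. Let $0<\sigma\leq1$, and put
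\[
 I:=\int_{\partial X}\bigl(H^++\sigma^{1-p'}(H^+)^{p'}\bigr).
\]
Suppose that $\sigma^{n-2}(|m|+I+b^{1/q})\leq c(\Lambda)$. Then, with $C=C(\Lambda)$:
\begin{enumerate}
\item[(a)] if $m\geq0$, then $\min_EP(E)\leq\A(m+CI)$;
\item[(b)] for every $\eps>0$ there is an interior chart of distortion at most $1+\eps$ and size $r$, with $r^{n-2}\leq C(\eps)\bigl(m+C(I+\sigma b)\bigr)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:push} with $h:=H^++2\eta$ and $J_*:=C_1(I+\sigma b)$. Take $a=0$ for (a), and $a=-\eta\zeta$ for (b), where $0<\zeta\leq1$ decays rapidly. By Lemma~\ref{lem:level},
\[
 G:=B(U)-B(1)\leq C(b+J_*^q).
\]
For large $C_1$, the smallness hypothesis and \eqref{eq:push} give $J:=J(U)<J_*$. By \eqref{eq:conf}, the smallest minimizer has no contact with $\partial X$.

In case (a), Theorem~\ref{thm:BZ} and the smallness hypothesis give
\[
 B(1)+G\leq\A(m+CI+2\sigma G+o(1))\leq\A(m+CI)+G+o(1)
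\]
as $\eta\to0$. In case (b), Lemma~\ref{lem:smooth}(a) gives an exterior with $H_{g_U}<0$ and mass $m+2J$. Apply Lemma~\ref{lem:chart}, (C2) and (C1).
\end{proof}

\section{A mass--capacity inequality with remainder}\label{sec:cap}

In this section, we prove Proposition~\ref{prop:cap}. It provides a chart that extends up to the given boundary and whose size is controlled by mass minus capacity. Where $H>0$, the double has negative scalar curvature, so we treat this first.

\begin{lemma}\label{lem:neg}
For every $\Lambda\geq2$ there is $\lambda_0>0$ with the following property. Let $N$ be an exterior with $H<0$, mass $|m|\leq\Lambda$, and an interior chart of distortion and size at most $\Lambda$. Suppose that $R\geq-\mu$, where $0\leq\mu\in C_c^\infty(N)$, $\int\mu\leq\Lambda$, and
\begin{equation}\label{eq:mu}
 \int\psi\mu\leq\lambda_0\int|d\psi|\qquad(0\leq\psi\in C_c^1(N)).
\end{equation}
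Then for all $\eps,\eta>0$ there is an interior chart of distortion at most $1+\eps$ and size $r$, with
\[
 r^{n-2}\leq C(\Lambda,\eps)\Bigl(m+C(\Lambda)\int\mu\Bigr)+\eta.
\]
\end{lemma}

\begin{proof}
We choose $\lambda_0\ll\lambda_1\ll1$. Starting from an interior chart of distortion at most $\Lambda$ and size $r\leq\Lambda'$, we shall construct one of distortion at most $1+\eps$ and size $r'$ with
\begin{equation}\label{eq:iterate}
 (r')^{n-2}\leq C(\eps)\Bigl(m+C\int\mu+C\lambda_1r^{n-1}\Bigr).
\end{equation}
Only the smallness of $\lambda_1$ will depend on $\Lambda'$. Take $\Lambda'$ large and iterate with $\eps=1$. The last term then contributes at most $r^{n-2}/2$, so the sizes stay below $\Lambda'$. One final application with the given $\eps$ proves the lemma.

\step{Step 1. Restrict to a region where $\mu$ is small.}
Choose an exterior inside $\{\chi<1\}$ with boundary area at most $Cr^{n-1}$, and let $E_0$ be a $0$-minimizer in it. By \eqref{eq:calib}, \eqref{eq:mu} and the Euclidean Sobolev inequality,
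\[
 \|\psi\|_{L^{n/(n-1)}(E_0)}+\int_{\partial E_0}\psi+\lambda_0^{-1}\int_{E_0}\psi\mu\leq C\int_{E_0}|d\psi|.
\]
Let $f$ vanish at infinity. For $\psi=|f|^p$, the right side is at most $C\|df\|_2^p$. H\"older's inequality then gives
\begin{equation}\label{eq:E0}
 \int_{\partial E_0}f^2\leq Cr\int_{E_0}|df|^2,\qquad
 \int_{E_0}f^2\mu\leq C\lambda_0^{1/q}\int_{E_0}|df|^2.
\end{equation}

Choose a smooth function $0\leq a\leq\lambda_1$, supported off $\overline{E_0}$ and very close to $\lambda_1$ in $L^n(N\setminus E_0)$. Let $E$ be an $a$-minimizer in $N$. By submodularity we may assume $E\supset E_0$, and $P(E)\leq P(E_0)$. Put $G:=E\setminus E_0$. By \eqref{eq:calib} and the Sobolev inequality of $N$,
\[
 \lambda_1\int_G\psi\leq2|D\psi|(E).
\]
For $\psi=f^2\mathbf 1_G$, \eqref{eq:E0} gives
\[
 |D\psi|(E)\leq2\|f\|_{L^2(G)}\|df\|_{L^2(E)}+Cr\|df\|_{L^2(E)}^2.
\]
Since $\lambda_1r\leq1$, these two inequalities imply $|D\psi|(E)\leq C\lambda_1^{-1}\int_E|df|^2$. Also $\int_Gf^2\mu\leq2\lambda_0|D\psi|(E)$ by \eqref{eq:mu} and \eqref{eq:calib}. For $\lambda_0\ll\lambda_1$ we conclude that
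\begin{equation}\label{eq:coercive}
 \int_Ef^2\mu\leq\frac12\int_E|df|^2.
\end{equation}

\step{Step 2. Restore nonnegative scalar curvature.}
On $E$ write $\mu=\mu_c+\mu_s$, where $\mu_c$ has compact support in $E$ and $\mu_s$ is supported in a thin neighborhood of $\partial E$. As the neighborhood shrinks, the Neumann solution of $2p\Delta U+\mu_sU=0$ on $N$ with limit one tends to $1$ in $C^1$, and its flux tends to zero. After this negligible conformal change, $R\geq-\mu_c$ on $E$.

Let $X_j$ be given by Lemma~\ref{lem:smooth}(a). By \eqref{eq:coercive} and Rellich's theorem, $\int f^2\mu_c\leq\int_{X_j}|df|^2$ for large $j$. Hence $2p\Delta U+\mu_cU=0$ has an admissible Neumann solution on $X_j$. Testing the equation with $U-1$ gives $J(U)\leq C\int\mu$. The metric $g_U$ has $R\geq0$ and $H\leq2\lambda_1$.

Lemma~\ref{lem:level}, applied to $E_0\cap\operatorname{int}X_j$, gives a $(C,b)$-isoperimetric region for $g_U$ of perimeter at most
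\[
 b:=C\Bigl(r^{n-1}+\bigl(\textstyle\int\mu\bigr)^q\Bigr).
\]
Smooth a $0$-minimizer of $(X_j,g_U)$. This gives an exterior with $H\leq3\lambda_1$ and boundary area at most $2b$. Corollary~\ref{cor:push}(b) applies to it with $\sigma=\lambda_1$ and $I\leq C\lambda_1b$. Now (C2) and (C1) give \eqref{eq:iterate}.
\end{proof}

For an exterior with nonempty boundary, let $\varphi$ be harmonic, equal to one on $\partial X$, and zero at infinity. The \emph{capacity} is $\cp:=c_n\int|d\varphi|^2$.

\begin{proposition}\label{prop:cap}
Let $X$ be $\Lambda$-bounded, with $R\geq0$ and $\partial X\neq\varnothing$. Suppose that \eqref{eq:trace} holds on $X$ and that $H\leq c(\Lambda)$. Then $\cp\leq C(\Lambda)$. For all $\eps,\eta>0$ there is a chart on $X$ of distortion at most $1+\eps$ for the metric $(1-\varphi/2)^{4/(n-2)}g$, whose size satisfies
\[
 r^{n-2}\leq C(\Lambda,\eps)\Bigl(m-\cp+C_0\int_{\partial X}H^+\Bigr)+\eta,\qquad C_0=C_0(\Lambda).
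\]
In particular, the expression in parentheses is nonnegative.
\end{proposition}

\begin{proof}
Corollary~\ref{cor:push}(b), with $\sigma=c(\Lambda)$, gives an interior chart on $X$ of bounded distortion and size. Its function $\chi$ is a test function for $\cp$, so $\cp\leq C$.

Take two copies of $X$ with the harmonic conformal factors
\[
 1-\tfrac12(1-\eta)\varphi\qquad\text{and}\qquad\eta+\tfrac12(1-\eta)\varphi.
\]
On $\partial X$ these agree and have opposite normal derivatives, so $(H_1+H_2)^+\leq CH^+$. Glue the copies, smooth the corner, and truncate the second end. The resulting exterior $N$ has mass $m-(1-\eta)\cp$ and inherits the interior chart.

By \eqref{eq:miao}, $R\geq-\mu$ for a smooth $\mu\leq CH^+\varrho_\delta+\mu'$, where $\mu'$ is supported near the collar and tends to zero in $L^n$. Thus $\int\mu\leq C\int H^++o(1)$. Integrating across the collar and using \eqref{eq:trace} on the first copy gives
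\[
 \int\psi\mu\leq\bigl(C\sup H^++o(1)\bigr)\int_N|d\psi|.
\]
Apply Lemma~\ref{lem:neg} and restrict the chart to the first copy.
\end{proof}

\section{The Robin flow}\label{sec:flow}

In this section, we prove the main estimate. From now on $(M,g)$ is as in Theorem~\ref{thm:quant}, scaled so that $m=1$, and $\eps$ is small.

A \emph{marked chart of type $(\eps,N)$} is an interior chart on a truncation of $M$, with distortion at most $1+\eps$ and $\int_{\R^n}|d\chi|^2\leq N$, together with a set $\mathcal P\subset\R^n$ of at most $N$ points. Its \emph{residual} is
\[
 \kappa:=\int_{\{\dist(\cdot,\mathcal P)>N\}}|d\chi|^2.
\]
Let $\kappa_\eps$ be the infimum of the residuals of marked charts of type $(\eps,N(\eps))$. The constant $N(\eps)$ is fixed at the end of this section. By Lemma~\ref{lem:chart} such charts exist when $N(\eps)$ is large, so $\kappa_\eps\leq N(\eps)$.

Let $X\subset M$ be a $\Lambda$-bounded exterior containing the distinguished end. In our application $\Lambda$ depends only on $n$. In this section $c,C$ depend only on $n$ and $\Lambda$. Let $\beta,V>0$, and suppose that we are given the following data.
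\begin{enumerate}
\item[(D1)] A function $d:X\to[0,\infty]$, zero near infinity. Its truncations $\min\{d,s\}$ are locally $1$-Lipschitz off a compact set $\mathcal C$ with $\Hn(\mathcal C)\leq\beta$.
\item[(D2)] A region $O_1$ with $P(O_1)+|O_1\cap\{d>0\}|\leq V$.
\item[(D3)] A smooth function $0\leq\vartheta\leq1$ with compact support in $\{d>D\}\setminus\mathcal C$, where $D=D(\Lambda,V)$ is sufficiently large.
\end{enumerate}

\begin{proposition}\label{prop:main}
There are $\lambda,\beta_0>0$, depending only on $n$ and $\Lambda$, with the following property. Suppose that $\beta\leq\beta_0$, $0<\lambda'\leq\lambda$, and
\[
 H\leq\lambda\vartheta+\lambda'+h,\qquad\int_{\partial X}(h+h^{p'})\leq\beta,
\]
where $h\geq0$ is continuous. Put $B:=\min_E\bigl(P(E)+\lambda^2\int_E\vartheta\bigr)$. Then
\[
 c(\eps)\kappa_\eps\leq\A(1)-B+C(\beta+\lambda'^2).
\]
The constants do not depend on $V$.
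\end{proposition}

The next lemma is the only place where (D1) and (D2) are used.

\begin{lemma}\label{lem:deep}
Let $U_0$ be admissible on $X$ with $J(U_0)\leq1$, and let $g'$ be $C$-comparable to $g_{U_0}$. Let $O$ be $(C,b)$-isoperimetric for $g'$, with $b\leq C$. There is a region $O'\subset O\cap\{d<D\}$ with
\[
 P_{g'}(O';O)\leq C(b+\beta+J(U_0)).
\]
\end{lemma}

\begin{proof}
Put $b':=b+\beta+J(U_0)$. By Lemma~\ref{lem:level} we may replace $O$ by $O\cap\{U_0<t\}$, $b$ by $b'$, and $g'$ by $g$. Let $y(s):=|O\cap\{d>s\}|$. The isoperimetric inequality for $O\setminus O_1$ gives $y(0)\leq C(V)$. For almost every $s$,
\[
 P(\{d>s\};O)\leq-y'(s)+\beta,\qquad y^{\frac{n-1}n}\leq C(-y'+b').
\]
If $-y'\geq b'$ almost everywhere on $(0,D)$, then $(y^{1/n})'\leq-c$ there, which is impossible for large $D$. Take $O':=O\cap\{d\leq s\}$ for some $s$ with $-y'(s)<b'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
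Since $\kappa_\eps\leq N(\eps)$, we may assume that $B\geq\A(1)/2$.

\step{Step 1. Remove the term $h$.}
Apply Proposition~\ref{prop:push} with $a=\lambda^2\vartheta$, the function $h+\eta$, and $J_*=1$. Call the result $U_0$, and put $J_0:=J(U_0)$, $B_0:=B(U_0)$ and $g_0:=g_{U_0}$. Lemmas~\ref{lem:level} and~\ref{lem:deep} give a region of $g_0$-perimeter at most $C$ on which $\vartheta=0$. Hence $B\leq B_0\leq C$. For every $\sigma\in(0,1]$,
\begin{equation}\label{eq:J0}
 J_0\leq C_\sigma\beta+\sigma(B_0-B).
\end{equation}
Thus $J_0<1$ if $\beta_0$ is small. By \eqref{eq:conf}, the smallest minimizer has $H_{g_0}\leq\lambda\vartheta+\lambda'$. Let $X_{-1}$ be a smoothing of it with $H_{g_0}\leq\lambda\vartheta+\frac32\lambda'$. Put $\beta':=\beta+J_0$.

\step{Step 2. Define the flow.}
Fix a small step $s$. Below, $o(1)$ refers to $s\to0$ with all other data fixed, uniformly for $0\leq k\leq1/s$. Put $t_0:=0$ and $\bar\lambda:=\exp(p)\lambda$. Given $g_k$, $t_k$ and $X_{k-1}$, minimize
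\[
 F_k(E):=P_{g_k}(E)+\lambda\exp(pt_k)\int_E\vartheta\,dV_g
\]
over regions in $X_{k-1}$. Let $X_k$ be obtained from the minimizer by Lemma~\ref{lem:smooth}(b), with $\eta=s^2$ and $k'=\bar\lambda\vartheta$. It is $s^2$-minimizing. On $(X_k,g_k)$ solve
\[
 \Delta v=0,\qquad-\partial_\nu v=1-v\ \text{ on }\Sigma:=\partial X_k,\qquad v\to0\text{ at infinity}.
\]
Then $0<v<1$. Let $\bar v$ be the mean of $v$ on $\Sigma$, put $J:=J(1+v)=c_n|\Sigma|(1-\bar v)$, and set
\[
 g_{k+1}:=(1+sv)^{\frac4{n-2}}g_k,\qquad t_{k+1}:=t_k+s\bar v.
\]
The masses satisfy $m_{k+1}=m_k+2sJ$.

We have $g_0\leq g_k\leq Cg_0$, $F_k(X_k)\leq C$ and $1\leq m_k\leq C$. Hence $(X_k,g_k)$ is $C$-bounded, with $C$ independent of $\lambda$. On $\Sigma$, \eqref{eq:conf} gives
\begin{equation}\label{eq:Hstep}
 (H_{g_{k+1}}-\bar\lambda\vartheta)^+\leq\bigl(H_{g_k}-\bar\lambda\vartheta-s(1-v)\bigr)^+.
\end{equation}
Off the contact set, each minimizer has $H\leq\bar\lambda\vartheta$. Therefore $H\leq\bar\lambda\vartheta+2\lambda'$ at every step.

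Let $V_k:=|X_k\setminus X_{k+1}|$. By \eqref{eq:almost} and $\int|dv|^2\leq C$,
\[
 \int_{\partial X_{k+1}}v\geq\bar v|\Sigma|-CV_k^{1/2}-s^2.
\]
Together with $F_k(X_{k+1})\geq F_k(X_k)-s^2$, this gives
\[
 F_{k+1}(X_{k+1})\geq(1+ps\bar v)F_k(X_k)-Cs(V_k^{1/2}+V_k+s).
\]
The $X_k$ have bounded perimeter in the fixed exterior $X$, so $\sum V_k$ is bounded independently of $s$. The errors therefore sum to $o(1)$, and $\exp(-pt_k)F_k(X_k)\geq F_0(X_0)-o(1)$. Since $X_k\subset X_0$, subtracting $(\lambda-\lambda^2)\int_{X_k}\vartheta\,dV_g$ yields
\begin{equation}\label{eq:area}
 \exp(-pt_k)|\Sigma|+\lambda^2\int_{X_k}\vartheta\,dV_g\geq B_0-o(1).
\end{equation}
The second term is at most $C\lambda$. In particular, $|\Sigma|\geq c$.

\step{Step 3. Estimate a single step.}
Let $\varphi$ and $\cp$ refer to $(X_k,g_k)$, and put $\zeta:=v-(J/\cp)\varphi$. Integration by parts gives
\[
 c_n\int\langle dv,d\varphi\rangle=J,\qquad
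 c_n\int|dv|^2=\bar vJ-c_n\int_\Sigma(v-\bar v)^2.
\]
Consequently
\begin{equation}\label{eq:identity}
 c_n\int|d\zeta|^2+c_n\int_\Sigma(v-\bar v)^2=\frac{\bar vJ}{\cp}\Bigl(\cp-\frac J{\bar v}\Bigr).
\end{equation}
Thus $J\leq\bar v\cp$. Since $|\Sigma|\geq c$ and $\cp\leq C$, this implies $\bar v\geq c$. Define
\[
 e_k:=\int_\Sigma(H-\bar\lambda\vartheta)^+,\qquad
 \Xi_k:=\Bigl(m_k-\cp+C_0\int_\Sigma H^+\Bigr)+\Bigl(\cp-\frac J{\bar v}\Bigr).
\]
For small $\lambda$, Proposition~\ref{prop:cap} applies. Both terms of $\Xi_k$ are nonnegative, and $\Xi_k\leq C$. There is a chart of bounded distortion and size $r$, with $r^{n-2}\leq C\Xi_k+o(1)$.

Apply Lemma~\ref{lem:deep} to the region given by (C3), and use the result as a competitor for $F_k$. It avoids a neighborhood of $\supp\vartheta$, so
\begin{equation}\label{eq:deep}
 |\Sigma\cap\supp\vartheta|+\lambda\int_{X_k}\vartheta\,dV_g\leq C(\Xi_k^q+\beta')+o(1).
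\end{equation}
Hence $\int_\Sigma H^+\leq e_k+C\lambda(\Xi_k^q+\beta')+o(1)$. For small $\lambda$ it follows that
\[
 m_k-J/\bar v\geq\tfrac12\Xi_k-C(e_k+\beta')-o(1).
\]
Put $\delta_k:=\A(\exp(-2t_k)m_k)-B_0$. In one step, $\exp(-2t_k)m_k$ changes by $-2s\exp(-2t_k)\bar v(m_k-J/\bar v)+O(s^2)$. Therefore
\begin{equation}\label{eq:d1}
 s^{-1}(\delta_{k+1}-\delta_k)\leq-c\,\Xi_k+C(e_k+\beta')+o(1).
\end{equation}
Corollary~\ref{cor:push}(a), with $\sigma=\lambda$, gives $|\Sigma|\leq\A(m_k)+C\int_\Sigma H^++s^2$. With \eqref{eq:area} and \eqref{eq:deep}, this yields
\begin{equation}\label{eq:d2}
 \delta_k\geq-C(\lambda\Xi_k^q+e_k+\beta')-o(1).
\end{equation}

If $\Xi_k\leq\frac12$, then $J\geq\bar v/2\geq c$, so $1-\bar v$ is bounded below. By \eqref{eq:identity}, we then have $1-v\geq c$ on $\Sigma$ outside a set of area $C\Xi_k$. The last statement is trivial if $\Xi_k>\frac12$. Since $(H-\bar\lambda\vartheta)^+\leq2\lambda'$, \eqref{eq:Hstep} gives
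\begin{equation}\label{eq:d3}
 s^{-1}(e_{k+1}-e_k)\leq-\frac{c_1}{\lambda'}e_k+C\Xi_k+o(1),\qquad e_0\leq C\lambda'.
\end{equation}

\step{Step 4. Find a step at which $\Xi_k$ is small.}
Set
\[
 w_k:=\min\Bigl\{w_*,\,C_1\lambda'\exp\Bigl(\frac{c_1ks}{2\lambda'}\Bigr)\Bigr\},\qquad
 L_k:=\delta_k+w_ke_k+C_1(2-ks)\beta'.
\]
Choose $w_*$ small, $C_1$ large, and then $\lambda$ small. Then $w_k=w_*$ for $ks\geq\frac12$, and \eqref{eq:d1}--\eqref{eq:d3} give
\begin{equation}\label{eq:lyap}
\begin{gathered}
 s^{-1}(L_{k+1}-L_k)\leq-c\,\Xi_k-\frac{cw_k}{\lambda'}e_k+o(1),\\
 L_k\geq-C(\lambda\Xi_k^q+e_k)-o(1).
\end{gathered}
\end{equation}
We claim that $L_k\geq-\lambda'^2$ for $ks\leq\frac12$, when $s$ is small. Otherwise $y:=-L_k$ lies in $[\lambda'^2/2,C\lambda]$ for $\frac12\leq ks\leq1$. By \eqref{eq:lyap}, it increases there at rate at least $c\min\{(y/\lambda)^{1/q},y/\lambda'\}$. Since $q>1$, it crosses this interval in time at most
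\[
 C\int_{\lambda'^2/2}^{C\lambda}\Bigl(\Bigl(\frac\lambda y\Bigr)^{1/q}+\frac{\lambda'}y\Bigr)dy
 \leq C\lambda+C\lambda'\log\frac1{\lambda'}<\frac14.
\]
This contradiction proves the claim.

By \eqref{eq:J0} with small $\sigma$,
\begin{align*}
 L_0+\lambda'^2&\leq\A(1)-B_0+C(J_0+\beta+\lambda'^2)\\
 &\leq\A(1)-B+C(\beta+\lambda'^2)=:\Delta.
\end{align*}
Summing \eqref{eq:lyap} shows that $\Delta\geq0$ and that $\Xi_k\leq C\Delta+o(1)$ for some $k$. Fix this $k$ and put $\xi:=\Xi_k+s^2$. It remains to prove $\kappa_\eps\leq C(\eps)\xi$. We may assume $\xi\leq\frac12$, so that $J\geq c$.

\step{Step 5. Construct a marked chart.}
We work on $(X_k,g_k)$, and constants may now depend on $\eps$. Let $(\Phi,\chi)$ be the chart of Proposition~\ref{prop:cap}, with energy at most $C\xi$. The function $\max\{\chi,\varphi\}$ extends by one to $\R^n$ with bounded energy. Since $v\leq\varphi$, the Sobolev inequality bounds the volume of $\{v-\chi>\eps/4\}$. By coarea, $S:=\Phi(\{v-\chi>t\})$ has bounded volume and perimeter for some $t\in(\eps/4,\eps/2)$.

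Let $\mathcal P$ be the set of centers of the unit lattice cubes in which $S$ has volume at least $\sigma$. There are at most $C/\sigma$ of them. By the relative isoperimetric inequality, the part of $S$ outside these cubes has volume at most $C\sigma^{1/n}$. On $\{\chi<1\}$ put
\[
 \varrho:=\bigl(n+1-\dist(\Phi,\mathcal P)\bigr)^+,\qquad
 \psi_t:=(v-\chi-\varrho-t)^+\quad(\eps/2\leq t\leq\eps),
\]
and extend $\psi_t$ by zero. Let $y(t):=|\{\psi_t>0\}|$. Then $y(\eps/2)\leq C\sigma^{1/n}$.

The equation for $v$ and \eqref{eq:almost} give
\[
 \int\langle d\psi_t,dv\rangle\leq\int_\Sigma\psi_t\leq\int|d\psi_t|+\xi.
\]
It follows that $\int|d\psi_t|^2\leq C(y(t)+\xi)$. For $t'>t$, the $L^1$ Sobolev inequality and \eqref{eq:almost} then give
\[
 (t'-t)\,y(t')^{\frac{n-1}n}\leq C(y(t)+\xi).
\]
If $y(\eps)>\xi$, the right side is at most $2Cy(t)$ for all $t\leq\eps$. For small $\sigma=\sigma(\eps)$, De Giorgi's iteration would give $y(\eps)=0$. Hence $y(\eps)\leq\xi$ and $\int|d\psi_\eps|^2\leq C\xi$.

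Define
\[
 \chi':=\min\bigl\{1,\bigl(\eps^{-1}(\chi+\psi_\eps+|\zeta|+\varrho)-1\bigr)^+\bigr\},
\]
with $\chi'=1$ where $\chi=1$. By \eqref{eq:identity}, its energy is at most $C$ in total and at most $C\xi$ on $\{\varrho=0\}$. Where $\chi'<1$, we have $(J/\cp)\varphi=v-\zeta\leq3\eps$. In particular, $\chi'=1$ on $\Sigma$.

Finally, $g_k=g_U$ for a $g$-harmonic function $U\geq1$ on $X_k$. The function $1-1/U$ is $g_k$-harmonic, so $1-1/U\leq\varphi$ by the maximum principle. Thus $(\Phi,\chi')$ has distortion $1+O(\eps)$ for $g$, where the implied constant is independent of $\eps$. Carry out this step with a small multiple of $\eps$, and choose $N(\eps)$ larger than the resulting bounds. We obtain a marked chart of type $(\eps,N(\eps))$ with residual at most $C(\eps)\xi$.
\end{proof}

\section{Separation of the marked points}\label{sec:sep}

In this section, we remove the shortcuts that a marked chart leaves open. Away from finitely many balls, a level set of $\chi$ does this at small cost. A wormhole between two of the balls may have a large neck, so it must be closed by a hypersurface that is minimal up to a small error.

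\begin{lemma}\label{lem:far}
Fix a marked chart of type $(\eps,N)$ and residual $\kappa$, and numbers $\sigma>0$, $\ell_0\geq1$. There are $t\in(\frac12,\frac34)$, $\ell\geq\ell_0$, and points $z_j$ at mutual distance at least $10\ell$, with the following properties. The radius $\ell$ and the number of points are at most $C(N,\sigma,\ell_0)$, and $\Hn(\{\chi=t\})\leq C(N)$. On $\mathcal G:=\R^n\setminus\bigcup B_\ell(z_j)$,
\[
 \int_{\mathcal G}|d\chi|^2\leq\kappa,\quad
 \Hn(\mathcal G\cap\{\chi=t\})\leq\sigma\kappa,\quad
 |\mathcal G\cap\{\chi>\tfrac14\}|\leq C(N)\kappa.
\]
If $\kappa=0$, then $\chi=0$ on $\mathcal G$.
\end{lemma}

\begin{proof}
Discard the unit lattice cubes within distance $N$ of $\mathcal P$, those on which $\chi$ has mean greater than $\frac18$, and those with energy $\kappa_Q>\sigma'\kappa$. Their number is at most $C(N,\sigma')$. On each remaining cube $Q$, the Sobolev--Poincar\'e inequality gives $|Q\cap\{\chi>\frac14\}|\leq C\kappa_Q^{n/(n-2)}$. Hence
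\[
 \sum_Q\int_{Q\cap\{\chi>1/4\}}|d\chi|\leq C\sum_Q\kappa_Q^q\leq C(\sigma'N)^{q-1}\kappa.
\]
Also $\int_{\{\chi>1/4\}}|d\chi|\leq C(N)$. Take $\sigma'$ small and choose $t$ by coarea. Cover the discarded cubes by balls of a common radius $\ell\geq\ell_0$. Whenever two centers are closer than $10\ell$, delete one and multiply $\ell$ by $11$. The last assertion holds because $\mathcal G$ is connected.
\end{proof}

\begin{lemma}\label{lem:attain}
If $\kappa_\eps=0$, there is a marked chart of type $(C\eps,C(\eps))$ with residual zero.
\end{lemma}

\begin{proof}
The manifold $M$ has bounded geometry. Fix a large dimensional constant $K$. Choose $r>0$ so small that $Kr\ll1$ and that, after rescaling by $1/r$, all balls of radius $10Kr$ are $\eps$-close to Euclidean in $C^1$. Apply Lemma~\ref{lem:far}, with $\sigma=\ell_0=1$, to a marked chart of very small residual $\kappa$. Let $\mathcal G_s:=\R^n\setminus\bigcup B_{\ell+s}(z_j)$.

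For $z\in r\mathbb Z^n\cap\mathcal G_1$, choose $x_z\in B_{\eps r}(z)$ uniformly and independently. With probability at least $1-C(M,\eps,r)\kappa$, the following hold:
\begin{itemize}
\item all $x_z$ lie in $\{\chi<t\}$;
\item the segments of length at most $Kr$ between them miss $\{\chi=t\}$;
\item the geodesics of length at most $2Kr$ between the points $p_z:=\Phi^{-1}(x_z)$ miss $\Phi^{-1}(\mathcal G\cap\{\chi=t\})$.
\end{itemize}
Indeed, the set of pairs whose short connecting geodesic meets a given set has measure at most a constant times the $\Hn$-measure of that set. Fix such a choice. Then $\dist(p_z,p_{z'})$ and $|x_z-x_{z'}|$ agree up to a factor $1+\eps$ whenever either is at most $Kr/2$. In normal coordinates, $z\mapsto p_z$ is therefore within $C\eps r$ of a rigid motion on each ball of radius $Kr/8$.

Let $\phi\geq0$ be a mollified product of tent functions. Its integer translates form a partition of unity that reproduces affine functions. For $y\in\mathcal G_2$, let $\Psi(y)$ be the Riemannian center of mass of the $p_z$ with weights $\phi(y/r-z)$. At scale $r$, the map $\Psi$ is $C\eps$-close in $C^1$ to a rigid motion. If $\Psi(y)=\Psi(y')$, the distance comparison gives $|y-y'|\leq C(n)r$, and hence $y=y'$. Near infinity, $\Psi$ is at bounded distance from $\Phi^{-1}$, so it is proper and covers the end. Take $\Psi^{-1}$, with a cutoff function that vanishes on $\mathcal G_4$ and equals one off $\mathcal G_3$, and mark the points $z_j$.
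\end{proof}

\begin{proposition}\label{prop:sep}
Fix a marked chart of type $(\eps,N)$ and residual $\kappa$, and let $0<\sigma<1$. There exist the following objects.
\begin{enumerate}
\item[(i)] Balls $B_j\subset\R^n$ with disjoint closures, whose number and radii are at most $C(N,\sigma)$, and $t\in(\frac12,\frac34)$ with $\Hn(\{\chi=t\})\leq C(N)$. We put
\[
 \Omega:=\{\chi<t\}\setminus\textstyle\bigcup\overline{B_j},\qquad O:=\Phi^{-1}(\Omega).
\]
\item[(ii)] An exterior $\widetilde X$ with a local isometry to $M$. Its smallest $0$-minimizer $E_*$ has $P(E_*)\leq C(N)$ and is mapped injectively onto an open set containing the distinguished end. We identify $E_*$ with this set, but compute perimeters in $\widetilde X$.
\item[(iii)] A function $0\leq h\in C_c^\infty(M)$ with $H_{\partial E_*}\leq h$ and $\int_M|d(h+h^{p'})|\leq\sigma\kappa$.
\item[(iv)] A set $\mathcal C\subset E_*\setminus O$, closed in $E_*$, with $\Hn(\mathcal C)\leq\sigma\kappa$. For $Y:=O\cup(E_*\setminus\mathcal C)$, the set $Y\cap\partial O$ lies in the spheres $\Phi^{-1}(\partial B_j)$, and no path in $Y\setminus O$ joins two different spheres.
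\end{enumerate}
If $\kappa=0$, then $\mathcal C=\varnothing$ and $\partial E_*\cap\partial\widetilde X=\varnothing$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:far} with $\ell_0=\ell_0(N,\sigma)$ large. It suffices to prove the bounds with $C(n)\sigma$ in place of $\sigma$. We identify subsets of $\{\chi<1\}$ with their images.

\step{Step 1. Choose walls around the points $z_j$.}
Fix a small dimensional constant $\theta$ and a large $r_0=r_0(N)$. Call $y\in\R^n$ \emph{good} if
\[
 \int_{B_r(y)}|d\chi|^2\leq\theta^2(r/r_0)^{2/n}r^{n-2}\qquad(0<r\leq r_0).
\]
The Sobolev inequality makes the mean of $\chi$ small on every ball of radius $r_0$. By the Poincar\'e inequality on dyadic balls, a good point has $\chi(y)\leq\frac18$ and
\begin{equation}\label{eq:good}
 |B_r(y)\cap\{\chi>\tfrac14\}|+r\int_{B_r(y)}|d\chi|\leq C\theta(r/r_0)^{1/n}r^n\qquad(r\leq r_0).
\end{equation}

Since $\chi$ is Lipschitz, the radii at which goodness fails are bounded below. By Vitali's lemma, the points of the annuli $\{2\ell\leq|y-z_j|\leq3\ell\}$ that are not good are covered by finitely many open balls $\mathcal B_i$, with radii satisfying $\sum r_i^{n-2+2/n}\leq C(N)\kappa$. By averaging, we can choose $\rho_j\in(2\ell,3\ell)$ so that the balls meeting the spheres $\partial B_{\rho_j}(z_j)$ satisfy
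\begin{equation}\label{eq:slice}
 \sum r_i^{n-1-p'}=\sum r_i^{n-3+2/n}\leq C(N)\kappa/\ell.
\end{equation}
Keep only these balls. Their radii are less than one when $\ell_0$ is large. The \emph{walls} are
\[
 S_j:=\partial B_{\rho_j}(z_j)\setminus\textstyle\bigcup\mathcal B_i.
\]
They consist of good points. The removed parts of the spheres have total area at most one. Let $\Gamma:=\bigcup S_j\cap\bigcup\partial\mathcal B_i$, which contains the edges of the walls.

\step{Step 2. Remove the edges.}
If $\Gamma=\varnothing$, as happens when $\kappa=0$, let $X^1$ be a truncation of $M$ containing the chart and put $h:=0$. Otherwise consider the balls $\mathcal B_i$ whose closures meet $\Gamma$. By \eqref{eq:good}, there are Lipschitz cutoff functions $\psi_i$, equal to one on $3\mathcal B_i\cap\{\chi\leq\frac14\}$ and supported in $4\mathcal B_i\cap\{\chi\leq\frac12\}$, with $\int|d\psi_i|\leq Cr_i^{n-1}$.

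Let $h$ be a close smooth majorant of $\max_iK\psi_i/r_i$, where $K$ is a large dimensional constant. By \eqref{eq:slice}, $\int|d(h+h^{p'})|<\sigma\kappa$ for large $\ell_0$. Let $E^1$ be an $h$-minimizer in a truncation of $M$ containing the chart. Comparison with $\{\chi<t\}$ gives $P(E^1)\leq C(N)$.

For $y\in\Gamma\cap\partial\mathcal B_i$, put $u(r):=r^{-n}|E^1\cap B_r(y)\cap\{\chi\leq\frac14\}|$. Inequality \eqref{eq:calib} with $\psi_i$ gives $u(r_i)\leq C/K$. Use \eqref{eq:calib} again with the analogous cutoff function on $B_r(y)$. The Sobolev inequality and \eqref{eq:good} give
\[
 u(r/2)^{\frac{n-1}n}\leq C\bigl(u(r)+\theta(r/r_0)^{1/n}\bigr).
\]
For large $K$ and small $\theta$, iteration shows that $u(r)\to0$. Thus $E^1$ has density zero at $y$, and $y\notin\overline{E^1}$.

Let $X^1$ be a smoothing of $E^1$. It is disjoint from $\Gamma$. After adding a small multiple of a fixed cutoff function to $h$, we have $H_{\partial X^1}\leq h$.

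\step{Step 3. Minimize in a covering space.}
In a neighborhood of $X^1$, the walls are hypersurfaces without edges. Let $\mathbb G$ be the $\mathbb Z_2$-vector space with basis $\{\mathbf e_j\}$. Take copies of $X^1$ indexed by $\mathbb G$, cut them along the walls, and reglue them so that crossing $S_j$ adds $\mathbf e_j$ to the index. This is a covering space on which $\mathbb G$ acts transitively in each fiber. Let $\widetilde X$ be the component containing the end of the zero copy, with its other ends truncated at a common large radius.

Put $L_0:=\sum_j\mathbf e_j\mathbf 1_{B_{\rho_j}(z_j)}$. Lifting each point $y\in X^1\cap\{\chi<t\}$ to the copy $L_0(y)$ gives a region with no boundary on the walls. Hence $P(E_*)\leq C(N)$.

Let $\tau$ be a nontrivial deck transformation of the component. The sets $E_*\setminus\tau E_*$ and $\tau^{-1}(\tau E_*\setminus E_*)$ are regions, and their perimeters add up to at most $2P(E_*)$. Both are therefore minimizers. Since $E_*$ is the smallest one, $E_*\cap\tau E_*=\varnothing$. This proves (ii). There is no contact where $H_{\partial\widetilde X}<0$, and (iii) follows.

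\step{Step 4. Make the remaining cuts.}
The index of the copy defines a function $L:E_*\to\mathbb G$ that is locally constant off the walls. The difference $L-L_0$ does not jump across the walls. Hence
\[
 E^\flat:=E_*\cap\{\chi<t\}\cap\{L\neq L_0\}
\]
is bounded and has perimeter, and therefore volume, at most $C(N)$. For fixed $j$, let $V(s)$ be the volume of $E^\flat\cap\{\ell+s<|y-z_j|<2\ell-s\}$. By \eqref{eq:calib} and the isoperimetric inequality,
\[
 V^{\frac{n-1}n}\leq C(-V'+\sigma\kappa).
\]
If $\kappa>0$, the argument of Lemma~\ref{lem:deep} gives $s\in(0,\ell/2)$ with $-V'(s)\leq\sigma\kappa$. If $\kappa=0$, then $V$ vanishes for $s\geq C(N)$, and the corresponding open set is empty. In either case we can choose $B_j:=B_{\ell+s}(z_j)$ so that $E^\flat\cap\partial B_j$ has area at most $C\sigma\kappa$, and is empty if $\kappa=0$. Set
\[
 \mathcal C:=\bigl(E_*\cap\{\chi=t\}\setminus\textstyle\bigcup B_j\bigr)\cup\bigl(E^\flat\cap\bigcup\partial B_j\bigr).
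\]
A point of $Y\cap\partial O$ lies on some $\partial B_j$ and has $L=\mathbf e_j$. The walls lie in $O$, so $L$ is locally constant on $Y\setminus O$. This proves (iv).
\end{proof}

\section{The exterior region and its length metric}\label{sec:final}

We now choose the region by a variational problem and apply Proposition~\ref{prop:main} to it. We then attach thin tubes, which correct its length metric at an arbitrarily small cost in area.

\begin{proof}[Proof of Theorem~\ref{thm:quant}]
Scale so that $m=1$, and write $\A:=\A(1)$. It suffices to prove the theorem for small $\eps$, with $C(n)\eps$ in place of $\eps$. If $\kappa_\eps>0$, choose a marked chart with residual $\kappa\leq2\kappa_\eps$. Otherwise use Lemma~\ref{lem:attain}, so that $\kappa=0$. Apply Proposition~\ref{prop:sep} with a small $\sigma=\sigma(\eps)$.

By \eqref{eq:calib}, $\int_{\partial E_*}(h+h^{p'})\leq\sigma\kappa$. For small $\sigma$, Corollary~\ref{cor:push}(a), applied to smoothings of $E_*$, gives $P(E_*)\leq\A(2)$. By Lemma~\ref{lem:chart} and (C3), $M$ contains a $(C(n),C(n))$-isoperimetric region $O_0$ with $P(O_0)\leq C(n)$. Thus every exterior in $M$ with boundary area at most $C(n)$ is $\Lambda(n)$-bounded.

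\step{Step 1. Define the depth.}
We have $\Hn(\partial\Omega)\leq C(\eps)$. Call $x\in\R^n\setminus\partial\Omega$ \emph{visible} if
\[
 \int_{\partial\Omega}|x-z|^{1-n}\,d\Hn(z)\leq c(n)\eps^n.
\]
By the weak type estimate for Riesz potentials, the other points form a bounded set of volume at most $C(\eps)$. The integral bounds the measure of the set of directions in which a ray from $x$ meets $\partial\Omega$. Hence visible points lie in $\Omega$. Moreover, any two visible points $x,y$ are joined by segments in $\Omega$ to a common point within $\eps|x-y|$ of their midpoint. Their distance in $\Omega$ is therefore at most $(1+2\eps)|x-y|$.

Let $d_Y$ be the length metric of the open set $Y$. Let $d$ be the $d_Y$-distance from the preimage of the visible set, with $d:=\infty$ on $\mathcal C$. Then (D1) and (D2) hold on every exterior in $E_*$ of bounded boundary area, for any $\beta>\sigma\kappa$, with $O_1$ the restriction of $O$ and $V=C(\eps)$. Fix the corresponding $D=D(\eps)$, and put
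\[
 W:=E_*\cap\{d>D\},\qquad W':=E_*\cap\{d>D+1\}.
\]

\step{Step 2. Minimize with bounded volume.}
We claim that, for some $V_0=V_0(\eps)$,
\begin{equation}\label{eq:inf}
 \inf\bigl\{P(E)+\lambda^2|E\cap W|:E\subset E_*,\ |E\setminus O|\leq V_0\bigr\}\leq\A-c(\eps)\kappa,
\end{equation}
where $E$ ranges over regions and $c(\eps)$ does not depend on $\sigma$.

Let $X$ be a smoothing of $E_*$, and let $\vartheta$ as in (D3) approximate $\mathbf 1_W$ in $L^1(X)$. In this step $o(1)$ refers to these approximations and to one further smoothing. Let $0\leq\zeta\leq1$ be smooth with compact support, equal to one on $X\setminus O$, with $\int_O\zeta\leq1$. Put
\[
 B_\vartheta(E):=P(E)+\lambda^2\int_E\vartheta,\qquad\Theta(x):=\operatorname{sgn}(x)|x|^{1/2}.
\]
For small $\theta=\theta(\eps)$, let $E\subset X$ be a region minimizing
\[
 \Theta\bigl(B_\vartheta(E)-\A\bigr)+\theta\int_E\zeta.
\]
Lemma~\ref{lem:deep}, applied to $O_0\cap\operatorname{int}X$, gives a competitor with $B_\vartheta\leq C(n)$ and $\int\zeta\leq1+|O_0\setminus O|\leq C(\eps)$. Hence $B_\vartheta(E)\leq C(n)$ and $|E\setminus O|\leq C(n)/\theta=:V_0$.

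Put $\delta:=\A-B_\vartheta(E)$ and $\lambda':=2\theta|\delta|^{1/2}$. For another region $E'$, let $u:=\int_{E'}\zeta-\int_E\zeta$. Since $\Theta^{-1}(x)=x|x|$, minimality gives
\[
 B_\vartheta(E')\geq B_\vartheta(E)-\lambda'u-\theta^2u^2.
\]
Thus $E$ has the regularity and first variation of a $(\lambda^2\vartheta+\lambda'\zeta)$-minimizer, and
\[
 H_{\partial E}\leq\lambda\vartheta+\lambda'+h+o(1).
\]
Every subregion of $E$ has $B_\vartheta\geq B_\vartheta(E)$. In particular \eqref{eq:calib} holds with $a=0$, so $\int_{\partial E}(h+h^{p'})\leq\sigma\kappa$. Proposition~\ref{prop:main}, applied to a smoothing of $E$, gives
\[
 \tfrac12c(\eps)\kappa\leq\delta+C(n)\bigl(\sigma\kappa+\theta^2|\delta|\bigr)+o(1).
\]
For small $\sigma$ and $\theta$ this implies \eqref{eq:inf}, with a smaller $c(\eps)$.

Let $C_*$ be a large dimensional constant. If $\kappa>0$ and $\sigma$ is small, \eqref{eq:inf} provides a region $E\subset E_*$ with
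\begin{equation}\label{eq:strict}
 P(E)+\tfrac12\lambda^2|E\cap W'|+C_*\Hn(\mathcal C)<\A,\qquad|E\setminus O|\leq V_0+1.
\end{equation}

\step{Step 3. The equality case.}
Suppose that no region satisfies \eqref{eq:strict}. Then $\kappa=0$, $\mathcal C=\varnothing$, and $\partial E_*$ is a minimizing boundary in the interior of $\widetilde X$. Let $E$ attain the infimum in \eqref{eq:inf}. The failure of \eqref{eq:strict} forces $|E\cap W|=0$ and $P(E)=\A$. Every subregion has perimeter at least $\A$. Replace $E$ by the smallest subregion of perimeter $\A$.

For every region $E'\subset\widetilde X$ we have $P(E'\cap E_*)\leq P(E')$. If $|E'\setminus E|\leq1$, the failure of \eqref{eq:strict} for $E'\cap E_*$ gives
\[
 P(E)\leq P(E')+\tfrac12\lambda^2|E'\cap W'|.
\]
Hence $\partial E$ is almost minimizing. Let $x$ be a regular point of $\partial E$. Either $x\in E_*$, or the tangent cones of $E_*$ at $x$ contain a half-space, so that $x$ is a regular point of $\partial E_*$. Thus $E_*$ is a ball or a half-ball near $x$. Since $d\leq D$ on $E$, the set $W'$ misses a neighborhood of $x$. Therefore $\partial E$ is minimal at $x$.

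By Theorem~\ref{thm:BZ}, $\overline E$ is a Schwarzschild exterior. Its map to $M$ is injective in the interior. If two boundary points have the same image, the two totally geodesic sheets are tangent there, and so coincide locally. The set of double points is thus open and closed in the horizon. Consequently the image $\widehat E$ is either an embedded Schwarzschild exterior, or all of $M$, obtained from one by identifying horizon points in pairs. In both cases the theorem holds with $F$ given by the isotropic coordinates and $G:=\{|x|>C(\eps)\}$.

\step{Step 4. Cut the region.}
Assume now that $E$ satisfies \eqref{eq:strict}. By coarea there is $s\in[D+1,D+1+2\lambda^{-2}]$ such that the level $\{d=s\}$ has area at most $\frac12\lambda^2|E\cap W'|$ in $E\setminus\mathcal C$. For a smoothing $X$ of $E_*$, submodularity and $P(E\cup X)\geq P(E_*)$ give $P(E\cap X)\leq P(E)+o(1)$.

Cover the compact set $\mathcal C\cap X$ by finitely many small balls of total perimeter at most $C_*\Hn(\mathcal C)+o(1)$. Remove them from $E\cap X\cap\{d<s\}$. Mollifying the indicator function and choosing a level set, we obtain a closed smooth region $E_1\subset Y$ with
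\[
 P(E_1)<\A,\qquad|E_1\setminus O|\leq V_0+2,\qquad d\leq C(\eps)\text{ on }E_1.
\]
The isoperimetric inequality gives $|\R^n\setminus\Phi(E_1\cap O)|\leq C(\eps)$.

\step{Step 5. Attach tubes.}
From here on, $C=C(n,\eps)$ and $\eps'=C(n)\eps$. Define $F:=\Phi$ on $O$. By Proposition~\ref{prop:sep}(iv), a point of $Y\setminus O$ with $d<\infty$ is joined in $Y\setminus O$ to exactly one sphere $\partial B_j$. Let $F$ send it to the center of $B_j$. Every excursion of a path from $O$ begins and ends on the same sphere. Cutting a path at its first and last visit to each sphere in turn gives
\begin{equation}\label{eq:lower}
 |F(x)-F(y)|\leq(1+\eps')d_Y(x,y)+C.
\end{equation}
Points of $E_1$ are at bounded $d_Y$-distance from visible points. Step~1 and \eqref{eq:lower} therefore give
\begin{equation}\label{eq:upper}
 d_Y(x,y)<(1+\eps')|F(x)-F(y)|+C\qquad(x,y\in E_1).
\end{equation}

Choose a locally finite set $\mathcal N\subset E_1$ that is $1$-dense for the length metric of each component. Its image is $C$-dense in $\R^n$. Fix $C'\gg C/\eps$. Join every two points of $\mathcal N$ whose images are at distance at most $3C'$ by a path in $Y$ with length bounded as in \eqref{eq:upper}. Near infinity use preimages of straight segments, which lie in $E_1$. Only finitely many other paths are needed.

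Put these paths in general position, add thin tubular neighborhoods of them to $E_1$, and round the corners. Since $n\geq3$, the added area and volume are arbitrarily small. We obtain a smooth closed region $\widehat E\subset Y$ with $\Hn(\partial\widehat E)<\A$. Each of its points is at bounded intrinsic distance from $\mathcal N$.

Given $x,y\in\widehat E$, follow the segment from $F(x)$ to $F(y)$ through points of $\mathcal N$ spaced about $C'$ apart. This shows that $\widehat E$ is connected and gives the upper bound in \eqref{eq:dist}. The lower bound follows from \eqref{eq:lower}, since $\widehat d_g\geq d_Y$. Finally, \eqref{eq:vol} holds with $G:=\widehat E\cap O$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $m_i=0$, then $M_i$ is Euclidean and no set needs to be removed. For the other indices, apply Theorem~\ref{thm:quant} with $\eps_i\to0$ so slowly that $C(n,\eps_i)m_i^{1/(n-2)}\to0$. Let $x_i\in\widehat E_i$ be arbitrary. By \eqref{eq:dist}, the maps $F_i-F_i(x_i)$ change distances by $o(1)$ on balls of any fixed radius about $x_i$. By \eqref{eq:vol} and the distortion bound, their images are $o(1)$-dense and the images of the measures $dV_{g_i}$ converge locally to Lebesgue measure. This is the required convergence.
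\end{proof}

\begin{remark}\label{rem:sharp}
Let $M_i$ be two-ended Schwarzschild manifolds with $m_i\to0$. Suppose that exterior regions $\widehat E_i$ with boundary area less than $\A(m_i)$ converge to $\R^n$ for all base points. The horizon minimizes area among hypersurfaces separating the ends, so $\widehat E_i$ contains both ends. All intrinsic balls of a fixed radius have almost Euclidean volume. By connectedness, some ball $B_2(x_i)$ has volume at least $c(n)$ on each side of the horizon. Each side satisfies the Euclidean isoperimetric inequality up to $o(1)$, and the horizon and $\partial\widehat E_i$ have area $o(1)$. Integrating this inequality shows that $B_R(x_i)$ has volume at least $2|B^{\R^n}_{R-2}|-o(1)$, a contradiction for large $R$. Thus the area bound in Theorem~\ref{thm:main} is optimal.
\end{remark}

\end{document}
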